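\documentclass[a4paper,11pt,oneside]{amsart}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,lmodern,geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\RP}{\R\mathbf{P}^2}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\B}{B_{\alpha\beta}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Diag}{Diag}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\title{Closed Kleinian flag manifolds are Anosov or solvable}
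\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a discrete subgroup of $\PGL_3(\R)$ acting properly and cocompactly on a connected open subset of the three-dimensional flag space is virtually solvable or Anosov. This determines the uniformizable closed flag manifolds whose holonomy is not virtually solvable, and answers a question of Falbel and Mion-Mouton.
\end{abstract}

\maketitle

\section{Introduction}

The most direct way to obtain a closed manifold locally modelled on a homogeneous space is to divide an open subset of the model by a discrete group. When the model is a flag manifold, Anosov groups provide many such quotients, and one would like to know whether there are others. In rank one there are: a singly degenerate surface subgroup of $\mathrm{PSL}_2(\mathbb{C})$ acts cocompactly on its connected domain of discontinuity without being convex cocompact \cite{Bers}. We show in this paper that for the flag space of the rank two group $\PGL_3(\R)$, the only other quotients come from virtually solvable groups.

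\subsection{Kleinian flag manifolds}
Let $\X$ be the space of \emph{flags} $(p,\ell)$, where $p\in\RP$ and $\ell$ is a projective line through $p$. The group $G=\PGL_3(\R)\simeq\SL_3(\R)$ acts transitively on $\X$, and a \emph{flag manifold} is a connected three-manifold with a $(G,\X)$-structure. It is \emph{Kleinian} if it is the quotient of a connected open set $\Omega\subset\X$ by a discrete subgroup $\Gamma\subset G$, which is then its holonomy group. The fibers of the projections $\pi_\alpha(p,\ell)=p$ and $\pi_\beta(p,\ell)=\ell$ are the \emph{$\alpha$- and $\beta$-circles}. The two circles through a flag $x$ form its \emph{bouquet} $\B(x)$.

Let $\sigma_1\geq\sigma_2\geq\sigma_3$ denote the singular values. A finitely generated subgroup $\Gamma\subset G$, with word length $|\cdot|$, is \emph{Anosov} if there are $c,\varepsilon>0$ such that
\begin{equation}\label{eq-anosov}
\frac{\sigma_2(\gamma)}{\sigma_3(\gamma)}\geq c\,e^{\varepsilon|\gamma|}\qquad\text{for all }\gamma\in\Gamma.
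\end{equation}
By \cite{KLP-Morse,BPS}, this is equivalent to the original definition of \cite{Labourie,GW}, and forces $\Gamma$ to be word-hyperbolic. Let $\Lambda_\Gamma\subset\X$ be the limit set of an Anosov group, that is, the set of attracting flags of its divergent sequences. Guichard--Wienhard \cite{GW} and Kapovich--Leeb--Porti \cite{KLP} proved that $\Gamma$ acts properly and cocompactly on
\[
\Omega_\Gamma=\X\setminus\bigcup_{x\in\Lambda_\Gamma}\B(x).
\]
The quotients include Barbot's circle bundles \cite{Barbot} and the Schottky flag manifolds of \cite{MM}. Solvable groups give further examples, such as the nil-manifolds recalled in \cite[\S1.3]{FM}.

\subsection{A converse to the Anosov construction}
Our main result is the following.

\begin{theoremintro}\label{thm-main}
Let $\Gamma\subset\PGL_3(\R)$ be a discrete subgroup acting properly discontinuously and cocompactly on a non-empty connected open subset $\Omega\subset\X$. If $\Gamma$ is not virtually solvable, then $\Gamma$ is Anosov and $\Omega$ is a connected component of $\Omega_\Gamma$.
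\end{theoremintro}

We do not assume that $\Gamma$ is hyperbolic or irreducible, nor that its singular values have any gap. Connectedness is needed. Indeed, let $F\subset\SL_2(\Z)$ be a non-abelian Schottky group, with domain of discontinuity $D\subset\R\mathbf{P}^1$. Then $\Z^2\rtimes F$ acts properly and cocompactly on the set $\R^2\times D$ of flags with an affine point and a direction in $D$.

The closest earlier result is due to Stecker \cite{Stecker}. For a group already known to be Borel Anosov, in any semisimple Lie group, he proved that all cocompact domains of discontinuity arise from the construction of \cite{KLP}. Kapovich and Leeb \cite{KL} characterized Anosov groups among uniformly regular ones by a cocompactness property in a compactification of the symmetric space. For arbitrary discrete groups, the rigidity theorems of Zimmer \cite{Zimmer}, van Limbeek--Zimmer \cite{vLZ} and Galiay \cite{Galiay} concern domains that are bounded in an affine chart, whereas $\Omega_\Gamma$ is often dense. Cano and Seade \cite{CS} studied the analogous problem in the complex projective plane.

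\subsection{Consequences for flag manifolds}
Combined with a theorem of Canary and Tsouvalas \cite{CT}, Theorem~\ref{thm-main} says which groups can uniformize a flag manifold.

\begin{corollaryintro}\label{cor-groups}
The holonomy group of a closed Kleinian flag manifold is virtually solvable, virtually free, or virtually a closed surface group. In particular, the holonomy morphism of a Kleinian flag structure on a closed hyperbolic three-manifold is never injective.
\end{corollaryintro}

Falbel and Mion-Mouton \cite{FM} introduced a surgery of flag manifolds. It is performed along a bouquet of two closed $\alpha$- and $\beta$-leaves having a neighbourhood isomorphic to an open subset of $\X$, which we call an \emph{embedded bouquet}. They showed that it preserves the class of Kleinian flag manifolds, and raised in \cite[\S1.3]{FM} the question of a Kleinian example which contains an embedded bouquet without coming from an Anosov group. There is no closed one, even with solvable holonomy.

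\begin{corollaryintro}\label{cor-bouquet}
If a closed Kleinian flag manifold $\Gamma\backslash\Omega$ contains an embedded bouquet, then $\Gamma$ is a virtually free Anosov group (possibly finite or virtually cyclic) and $\Omega$ is a connected component of $\Omega_\Gamma$.
\end{corollaryintro}

\subsection{Strategy of the proof}
Suppose first that both singular value gaps tend to infinity in $\Gamma$. In Section~\ref{sec-regular} we follow explicit curves of $\Omega$ to its boundary. The translates of a compact set met along the way give paths in $\Gamma$, from which we obtain \eqref{eq-anosov}.

The main difficulty is to exclude sequences for which one gap stays bounded. Such a sequence forces the complement of $\Omega$ to contain pieces of surfaces. In Section~\ref{sec-singular} we zoom in at the edge of one of them and find a bounded orbit of the diagonal group in $G/\Gamma$. An isolation argument then yields a subgroup $\Z^2\subset\Gamma$, from which we derive a contradiction. The zooming argument is in the spirit of Benz\'ecri's compactness theorem \cite{Benzecri}, and the isolation argument is inspired by Benoist's treatment of triangles in divisible convex sets \cite{Benoist4}.

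\subsection{Further questions}
We do not list the domains divided by virtually solvable groups, and our results say nothing about non-Kleinian flag structures. It is natural to ask whether a closed flag manifold with Zariski dense holonomy and non-surjective developing map must cover an Anosov quotient. One can also ask for an analog of Theorem~\ref{thm-main} for the complete flags of $\R^n$.

\section{Dynamics on a cocompact domain}

This section gathers the facts used in both halves of the proof. We write $[p,q]$ for the line through two points, and $p^*$ for the pencil of lines through $p$. Two flags $(p,\ell)$ and $(p',\ell')$ are \emph{transverse} if $p\notin\ell'$ and $p'\notin\ell$. Projective duality exchanges points and lines and preserves the hypotheses and conclusion of Theorem~\ref{thm-main}. We freely use the dual of any statement already proved.

\subsection{Divergent sequences}
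By the Cartan decomposition, every sequence going to infinity in $G$ has a subsequence which is regular, singular, or the inverse of a singular sequence, in the following sense (compare \cite[\S2]{MM}). All convergences below are locally uniform.

For a \emph{regular} sequence $(g_n)$, both $\sigma_1/\sigma_2$ and $\sigma_2/\sigma_3$ tend to infinity, and there are an \emph{attracting flag} $x_+=(p_+,\ell_+)$ and a \emph{repelling flag} $x_-=(p_-,\ell_-)$ such that
\[
g_nt\to p_+\ \text{ for } t\notin\ell_-,\qquad g_nm\to\ell_+\ \text{ for } m\notin p_-^*.
\]
The sequence $(g_n^{-1})$ is regular, with $x_+$ and $x_-$ exchanged.

For a \emph{singular} sequence, $\sigma_1/\sigma_2\to\infty$ while $\sigma_2/\sigma_3$ is bounded, the model being $\Diag(n,1,1)$. There are a \emph{centre} $p_+$, an \emph{axis} $\ell_-$ and a projective isomorphism $\varphi\colon\ell_-\to p_+^*$ such that
\begin{equation}\label{eq-singular}
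\begin{aligned}
g_nt&\to p_+ &&\text{for } t\notin\ell_-, &\qquad g_nm&\to\varphi(m\cap\ell_-)&&\text{for } m\neq\ell_-,\\
g_n^{-1}m&\to\ell_-&&\text{for } m\notin p_+^*, & g_n^{-1}t&\to\varphi^{-1}([p_+,t])&&\text{for } t\neq p_+.
\end{aligned}
\end{equation}

Two flags $w,w'$ are \emph{dynamically related} by $(g_n)$ if $g_nw_n\to w'$ for some $w_n\to w$. For a divergent sequence of a group acting properly on an open set, $w$ and $w'$ cannot both lie in this set (see \cite{Frances}).

\begin{lemma}\label{lem-dynamics}
\leavevmode
\begin{enumerate}
\item Let $(g_n)$ be regular, $t\notin\ell_-$, and $\tau$ be a neighbourhood of $[t,p_-]$ in $t^*$. For any $\varepsilon>0$ and large $n$, the set $g_n\tau$ contains all lines through $g_nt$ at distance at least $\varepsilon$ from $\ell_+$.
\item Let $(g_n)$ be singular, $t\in\ell_-$, $m\in t^*\setminus\{\ell_-\}$ and $t'\in\varphi(t)\setminus\{p_+\}$. Then $(t,m)$ and $(t',\varphi(t))$ are dynamically related.
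\end{enumerate}
\end{lemma}
\begin{proof}
1. Such a line contains a point $u$ at a definite distance from $\ell_+$, and $g_n^{-1}u$ is close to $p_-$.

2. Since $g_n^{-1}t'\to t$, there are lines $m_n\to m$ through $g_n^{-1}t'$. Then $g_nm_n\to\varphi(t)$.
\end{proof}

An element $g$ is \emph{loxodromic} if its eigenvalues satisfy $|\lambda_1|>|\lambda_2|>|\lambda_3|$. We denote the corresponding fixed points by $p_+(g)$, $p_0(g)$, $p_-(g)$, and the flags of the regular sequence $(g^n)$ by $x_\pm(g)=(p_\pm(g),\ell_\pm(g))$.

\subsection{Standing assumptions}
Until the end of Section~\ref{sec-singular}, $\Gamma$ and $\Omega$ are as in Theorem~\ref{thm-main}, and $\Gamma$ is not virtually solvable. We fix a compact set $K\subset\Omega$ such that $\Gamma\cdot\Int(K)=\Omega$. As $\Omega$ is connected, $\Gamma$ is finitely generated. Passing to a subgroup of finite index, we assume that the Zariski closure of $\Gamma$ is connected, so that a point or line with finite orbit is fixed. The group $\Gamma$ fixes no flag, hence fixes at most one point and at most one line.

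A point or a line is \emph{ordinary} if it is not fixed by $\Gamma$. A flag is ordinary if its point and its line are, and a loxodromic element $g$ is ordinary if $x_\pm(g)$ are.

The group $\Gamma$ contains ordinary loxodromic elements. If $\Gamma$ is irreducible, its Zariski closure is $\SL_3(\R)$ or a conjugate of $\mathrm{SO}(2,1)$, and this follows from \cite{BL}. Otherwise $[\Gamma,\Gamma]$ acts on the two-dimensional subquotient of $\R^3$ as a non-solvable subgroup of $\SL_2(\R)$, and any element with hyperbolic image will do.

\begin{lemma}\label{lem-generic}
Given finitely many ordinary points $p_i$ and ordinary lines $\ell_j$, there is $v\in\Gamma$ such that $vp_i\notin\ell_j$ and $p_i\notin v\ell_j$ for all $i,j$. In particular, if $g\in\Gamma$ is an ordinary loxodromic element, the orbit of any ordinary flag has $x_+(g)$ in its closure.
\end{lemma}
\begin{proof}
Each condition is Zariski open. It is non-empty, because if $\Gamma p_i\subset\ell_j$, the span of $\Gamma p_i$ would be $p_i$ or $\ell_j$ and would be invariant. For the last claim, make the flag transverse to $x_-(g)$ and apply $g^n$.
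\end{proof}

The proof takes place mostly in the projective plane and its dual. We set
\[
O=\pi_\alpha(\Omega),\qquad O^*=\pi_\beta(\Omega).
\]
These are connected invariant open sets of points and of lines, and we denote by $P$ and $L$ their respective complements.

\begin{lemma}\label{lem-convex}
If $P$ contains an ordinary line, then Theorem~\ref{thm-main} holds for $(\Gamma,\Omega)$.
\end{lemma}
\begin{proof}
The lines contained in $P$ form an infinite closed invariant family. Suppose they all pass through a point $c$. Then $O$ projects into a complementary arc of this family in $c^*$, and the endpoints of this arc give a fixed flag, which is impossible.

Hence the component $C$ of the complement of their union which contains $O$ is an invariant properly convex open set. The group $\Gamma$ acts properly on $C$, and thus on the connected set $\pi_\alpha^{-1}(C)$. By cocompactness $\Omega$ is closed in this set, so $\Omega=\pi_\alpha^{-1}(C)$ and $\Gamma\backslash C$ is compact. Therefore $\Gamma$ is virtually a hyperbolic surface group, $C$ is strictly convex \cite{Benoist1}, and $\Gamma$ is Anosov with limit set the set of flags tangent to $\partial C$ \cite[Proposition 6.1]{GW}. The bouquets of these flags miss $\Omega$ and cover its boundary.
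\end{proof}

By this lemma and its dual, we may assume from now on:
\begin{equation}\label{eq-N}
\text{$P$ contains no ordinary line, and $L$ contains no pencil $p^*$ with $p$ ordinary.}
\end{equation}

\subsection{Lunes and walls}
A \emph{segment} is an open arc of a line with two distinct endpoints. A \emph{sector} with vertex $q$ is given by an open arc of $q^*$ with two distinct endpoints, its \emph{boundary lines}. We identify it with the open set of points other than $q$ lying on the lines of the arc.

\begin{definition}
A \emph{lune} is a sector $S\subset O$ whose vertex is in $P$ and whose lines are in $L$. Dually, a \emph{wall} is a segment $I\subset P$ of a line $\ell_I\in L$, such that any other line meeting $I$ is in $O^*$.
\end{definition}

A sector which is a limit of lunes is itself a lune.

\begin{lemma}\label{lem-limit}
\leavevmode
\begin{enumerate}
\item For any regular or singular sequence of $\Gamma$, we have $p_+\in P$ and $\ell_-\in L$. In particular, $x_\pm\in P\times L$ for a regular sequence.
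\item Consider a singular sequence of $\Gamma$ and a segment $J\subset\ell_-$. If $J\subset O$, then $\varphi(J)$ is a lune. If the lines $\varphi(t)$, $t\in J$, are in $O^*$, then $J$ is a wall.
\item $\Omega$ is a connected component of $\Omega'=\{(t,m)\in\X\mid t\in O,\ m\in O^*\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. By duality it suffices to show that $p_+\in P$. Suppose the sequence is regular and $p_-$ is ordinary. By \eqref{eq-N} and openness, $\Omega$ contains a flag $(t,[t,p_-])$ with $t\notin\ell_-$. By Lemma~\ref{lem-dynamics}(1) it is dynamically related to all $(p_+,m)$ with $m\neq\ell_+$. Since $\Omega$ is open, $p_+\in P$.

Applied to a loxodromic element, this shows that $P$ contains an ordinary point. If the sequence is regular and $p_-$ is fixed, then $\ell_-$ is ordinary. Thus $P$ has a point outside $\ell_-$, whose images converge to $p_+$.

Suppose finally that the sequence is singular. For each ordinary $t\in\ell_-$, $\Omega$ contains a flag $(t',[t',t])$ with $t'\notin\ell_-$, whose images converge to $(p_+,\varphi(t))$. Hence again $p_+\in P$.

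2. If $t\in\ell_-\cap O$, some $(t,m)$ is in $\Omega$, and $m\neq\ell_-$. Then $\varphi(t)\in L$ by Lemma~\ref{lem-dynamics}(2). A point $t'\neq p_+$ of $\varphi(t)$ is in $O$, because $\gamma_n^{-1}t'\to t$, where $(\gamma_n)$ is our sequence. The second claim is dual to the first.

3. Let $w\in\partial\Omega$. Then $w=\lim\gamma_nk_n$ with $k_n\to k=(t,m)\in K$ and $(\gamma_n)$ divergent. Suppose $(\gamma_n)$ is regular. Since $t\neq p_-$ and $m\neq\ell_-$, we have $t\notin\ell_-$ or $p_-\notin m$. Hence $w\in\B(x_+)$, and $w\notin\Omega'$. If $(\gamma_n)$ is singular, then either $t\notin\ell_-$ and $\pi_\alpha(w)=p_+\in P$, or $t\in\ell_-$ and $\pi_\beta(w)=\varphi(t)\in L$. The third case is dual.
\end{proof}

\subsection{Fans}
The set $\Omega'$ is not known to be connected, so we need a way to recognize flags of $\Omega$. We call a point $f$ an \emph{$\varepsilon$-fan} at a flag $(p,\ell)$ if $f$ is $\varepsilon$-close to $p$, and every line through $f$ at distance at least $\varepsilon$ from $\ell$ is in $O^*$. By \eqref{eq-N} and Lemma~\ref{lem-dynamics}(1), there are $\varepsilon$-fans for all $\varepsilon>0$ at the attracting flag of an ordinary loxodromic element.

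\begin{lemma}\label{lem-fan}
Every ordinary loxodromic element of $\Gamma$ has two conjugates $g,g'$ in $\Gamma$ with the following property. The flag $x'=(p',\ell')=x_+(g')$ is transverse to $x_+(g)$, and there is $t_0\in\ell_+(g)\setminus\ell'$ such that
\[
(t_0,[t_0,f])\in\Omega
\]
for every $\varepsilon$-fan $f$ at $x'$ with $\varepsilon$ small enough.
\end{lemma}
\begin{proof}
Let $g$ be the given element and $(p_\pm,\ell_\pm)$ its flags. Choose a conjugate $g'$ with $x'$ transverse to both of them. By \eqref{eq-N}, $\Omega$ contains a flag $(t,[t,p_+])$ with $t\notin\ell_+$. Apply Lemma~\ref{lem-dynamics}(1) to $(g^{-n})$ and to a small arc of $\alpha$-circle through this flag. We get a point $t_1$ near $p_-$, hence outside $\ell_+\cup\ell'$, such that $(t_1,[t_1,p_+])$ and $(t_1,[t_1,p'])$ are both in $\Omega$.

The connected set $O$ meets $\ell_+$. Follow a path in $O$ from $t_1$ to $\ell_+$ avoiding the point $\ell_+\cap\ell'$, and stop it at its first point $t_0$ on $\ell_+\cup\ell'$. Exchanging $g$ and $g'$ if necessary, we have $t_0\in\ell_+$, and the stopped path $c$ is disjoint from $\ell'$. For small $\varepsilon$, the flags $(c(s),[c(s),f])$ form a path in $\Omega'$ starting in $\Omega$. We conclude by Lemma~\ref{lem-limit}(3).
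\end{proof}

\subsection{Signs of eigenvalues}
We view $\Gamma$ in $\SL_3(\R)$, and call an ordinary loxodromic element $g$ \emph{flipping} if $\lambda_3<0$. Then $\lambda_1\lambda_2<0$, so $g$ exchanges the two arcs of $\ell_+(g)\setminus\{p_+(g),p_0(g)\}$. The next lemma is a variant of Benoist's criterion for the existence of an invariant cone \cite{Benoist-cones}.

\begin{lemma}\label{lem-flip}
If $\Gamma$ is reducible or contains a singular sequence, then it contains a flipping element.
\end{lemma}
\begin{proof}
We first show that $\Gamma$ preserves no properly convex open set $C$. If $\Gamma$ is reducible, we may assume by duality that it fixes a point. This point is not in $C$, as $\Gamma$ is infinite and acts properly on $C$. The lines joining it to $C$ form an arc, whose endpoints give a fixed flag, a contradiction.

If $(\gamma_n)$ is a singular sequence, then $p_+\in\partial C$. For $t\in C$, the limits $\varphi^{-1}([p_+,t])$ of $\gamma_n^{-1}t$ fill a segment $s\subset\partial C$. Let $\Delta\subset C$ be an open triangle with base $s$. It contains all points of $C$ close to any given point of $s$, so each compact subset of $C$ lies in $\gamma_n\Delta$ for large $n$. Thus $C$ is a limit of triangles, hence a triangle, and $\Gamma$ is virtually abelian, a contradiction.

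Now let $h\in\Gamma$ be an ordinary loxodromic element with positive eigenvalues. Represent $p_\pm(h)$ by vectors $p_\pm$ and $\ell_\pm(h)$ by linear forms $\ell_\pm$, with $\langle\ell_-,p_+\rangle=1$. For $v\in\Gamma$ let
\[
a(v)=\langle\ell_-,vp_+\rangle,\qquad b(v)=\langle v\ell_+,p_-\rangle.
\]
If $a(v)b(v)\neq0$, then for large $n$ the element $h^nv$ is ordinary loxodromic, and its top eigenvalue has the sign of $a(v)$. Its inverse is flipping if $a(v)<0$.

Suppose that $a\geq0$ on $\Gamma$. The closed convex cone spanned by $\Gamma p_+$ is then invariant and contained in $\{\ell_-\geq0\}$. It is not a ray or a half-space, since $x_\pm(h)$ are ordinary. It is not a planar sector, a half-plane or a dihedron, since no flag is fixed. It is therefore the cone over a properly convex domain, which was excluded.

So $a(v_1)<0$ for some $v_1$. Choose $v_2$ with $a(v_2)$, $b(v_2)$ and $b(v_1v_2)$ non-zero. If $a(v_2)<0$ we are done. Otherwise $a(v_1h^jv_2)<0$ for large $j$. Moreover $j\mapsto b(v_1h^jv_2)$ is a non-zero combination of real exponentials, so it does not vanish for large $j$.
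\end{proof}

We end with a remark on affine groups.

\begin{lemma}\label{lem-affine}
Assume that $\Gamma$ fixes a line $\ell_\infty$, and contains a regular or singular sequence with $\ell_-=\ell_\infty$ and $p_+\notin\ell_\infty$. Then $\Gamma$ contains a singular sequence with ordinary axis.
\end{lemma}
\begin{proof}
Let $g\in[\Gamma,\Gamma]$ be ordinary loxodromic. In the affine chart $\RP\setminus\ell_\infty$ with origin $p_0(g)$, it is a hyperbolic linear map $B$ of determinant one. The given sequence reads $\gamma_n(t)=A_nt+v_n$, with $A_n\to0$ and $v_n$ bounded. Choose $j_n$ with $1\leq\|A_nB^{j_n}\|\leq\|B\|$. Since $\det A_n\to0$, the $3\times3$ matrices of the affine maps $\gamma_ng^{j_n}$ subconverge to a matrix of rank two, whose image is not $\ell_\infty$. The inverse sequence is singular, and its axis is this image.
\end{proof}

\section{Groups without singular sequences}\label{sec-regular}

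In this section we assume that $\Gamma$ contains no singular sequence, and we prove that it is Anosov. Every divergent sequence of $\Gamma$ now has a regular subsequence.

\subsection{Rays}
Let $g$, $x'$ and $t_0$ be as in Lemma~\ref{lem-fan}, with $g$ flipping if $\Gamma$ is reducible. Let $N$ be a compact neighbourhood, disjoint from $\ell'$, of the arc of $\ell_+(g)$ joining $t_0$ to $p_+(g)$ in the complement of $\ell'$. Fix an $\varepsilon$-fan $f\notin N\cup\ell_+(g)$ at $x'$, with $\varepsilon$ so small that $[t,f]\in O^*$ for all $t\in N$ and that Lemma~\ref{lem-fan} applies. Write $w(t)=(t,[t,f])$.

Let $V$ be a small compact neighbourhood of $x_+(g)$. For each $x=(p,\ell)\in V$, we have $f\notin\ell$, and $\ell\cap N$ contains an arc from a point $t_x$ close to $t_0$ to $p$. Enlarging $K$, we can assume that $w(t_x)\in\Int(K)$ for all $x\in V$.

If $x\in V\cap(P\times L)$, let $q_x$ be the first point of $P$ on this arc. The path $w(t)$, $t\in[t_x,q_x)$, lies in $\Omega'$, hence in $\Omega$, and it leaves every compact subset of $\Omega$. We can therefore choose points $t_j\to q_x$ on the arc and elements $\delta_j\in\Gamma$ with
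\[
\delta_0=1,\qquad w(t_j)\in\delta_jK,\qquad \delta_jK\cap\delta_{j+1}K\neq\varnothing.
\]
We call $(\delta_j)$ the \emph{ray} of $x$. Its steps $\delta_j^{-1}\delta_{j+1}$ lie in a finite set independent of $x$.

\begin{lemma}\label{lem-ray}
The ray of $x=(p,\ell)$ has attracting flag $(q_x,\ell)$. The pairs $\delta_j^{-1}(f,\ell)$ stay in a compact set of non-incident pairs, independent of $x$ and $j$.
\end{lemma}
\begin{proof}
Consider flags $x_n=(p_n,\ell_n)\to(p,\ell)$, elements $\gamma_n$ of their rays, and the corresponding points $t_n\in\ell_n\cap N$. We may assume that $t_n\to t$ and $\gamma_n^{-1}w(t_n)\to(u,m)\in K$. If $(\gamma_n)$ is bounded, the pairs $\gamma_n^{-1}(f,\ell_n)$ subconverge to a non-incident pair. Otherwise we may assume that it is regular, with flags $(p_\pm,\ell_\pm)$.

Since $[t,f]\in O^*$ and $\ell_+\in L$, the line $m$ passes through $p_-$. As $u\neq p_-$ and $m\neq\ell_-$, we get $u\notin\ell_-$, hence $t=p_+$. Any limit $\lambda$ of $\gamma_n^{-1}\ell_n$ is a line of $L$ through $u$. It differs from $m=[u,p_-]$, so $p_-\notin\lambda$. It follows that $\ell=\ell_+$. Then $f\notin\ell_+$, so $\gamma_n^{-1}(f,\ell_n)$ subconverges to the non-incident pair $(p_-,\lambda)$. This proves both claims.
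\end{proof}

\subsection{Linear growth}
Let $R$ be the stabilizer of the standard pair $([e_3],[e_1,e_2])$. For a block diagonal matrix $y=\Diag(A,c)\in R$, let $\nu(y)$ be the smallest singular value of $A/|c|$. Then
\[
\nu(yy')\geq\nu(y)\nu(y'),\qquad\text{and}\qquad \nu(y)=\sigma_2(y)/\sigma_3(y)\ \text{ if }\nu(y)\geq1.
\]

Fix a compact set $\mathcal P$ of non-incident pairs, containing the one of Lemma~\ref{lem-ray}. We say that $\gamma\in\Gamma$ is \emph{adapted} to $x=(p,\ell)\in V$ if $\gamma^{-1}(f,\ell)\in\mathcal P$. We can then write
\[
\gamma=h_x\,y_\gamma\,c_\gamma,\qquad y_\gamma\in R,
\]
where $h_x$ sends the standard pair to $(f,\ell)$, and $h_x,c_\gamma$ lie in a compact set depending only on $\mathcal P$ and $V$. We need two observations.
\begin{enumerate}
\item[(a)] For each $C$, the conditions $C^{-1}\leq\nu(y_\gamma)\leq C$ and $C^{-1}\leq\nu(y_{\gamma'}^{-1}y_\gamma)\leq C$ confine respectively $\gamma$ and $\gamma'^{-1}\gamma$ to a finite set independent of $x$. Indeed, these elements then have two singular values with bounded ratio.
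\item[(b)] If $\gamma_n$ is adapted to $(p_n,\ell_n)$ and $(\gamma_n)$ is regular with attracting line $\lim\ell_n$, then $\nu(y_{\gamma_n})\to\infty$. Indeed, the attracting line of $(y_{\gamma_n})$ is $[e_1,e_2]$, so $|c|$ is the smallest singular value.
\end{enumerate}

\begin{proposition}\label{prop-growth}
There is $C>0$, depending only on $\mathcal P$, with the following property. If $\gamma$ is adapted to $x\in V\cap(P\times L)$ and $\nu(y_\gamma)\geq C$, then $\gamma$ is at word distance at most $C$ from the ray of $x$, and $|\gamma|\leq C\log\nu(y_\gamma)$.
\end{proposition}
\begin{proof}
Write $z=y_\gamma$ and $y_j=y_{\delta_j}$. The elements $y_0$ and $y_j^{-1}y_{j+1}$ lie in a fixed compact set, so multiplying by them or their inverses changes $\nu$ by a factor at most some $C_0\geq1$.

Assume $\nu(z)\geq2C_0$. Then $\nu(y_0^{-1}z)\geq2$. On the other hand $\nu(y_j)\to\infty$ by (b), and $\nu(z)\geq\nu(y_j)\nu(y_j^{-1}z)$, so $\nu(y_j^{-1}z)\to0$. Hence
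\[
2\leq\nu(y_j^{-1}z)\leq2C_0\qquad\text{for some }j.
\]
By (a), $\delta_j^{-1}\gamma$ lies in a fixed finite set, which is the first claim. We also get $2\nu(y_j)\leq\nu(z)\leq C_1\nu(y_j)$ for a constant $C_1$.

Since $\delta_j$ is adapted to $x$, we can repeat the argument with $\delta_j$ in place of $\gamma$, as long as $\nu\geq2C_0$. After at most $\log_2\nu(z)$ steps of bounded word length, we reach an adapted element with $2C_0/C_1\leq\nu<2C_0$. It lies in a fixed finite set by (a).
\end{proof}

\begin{lemma}\label{lem-ordinaryflags}
The attracting and repelling flags of any regular sequence of $\Gamma$ are ordinary.
\end{lemma}
\begin{proof}
Up to inversion and duality, it is enough to exclude a sequence $(\gamma_n)$ whose attracting point is a fixed point $p_\infty$ of $\Gamma$. In this case $g$ is flipping and $p_0(g)=p_\infty$. The repelling line of $(\gamma_n)$ is ordinary by Lemma~\ref{lem-affine}. So $P$ has an ordinary point outside this line, whose images form a sequence $u_n\to p_\infty$ in $P\setminus\{p_\infty\}$. After extracting and applying an element of $\Gamma$, the lines $[p_\infty,u_n]$ converge to a line other than $\ell_-(g)$.

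At its saddle point $p_\infty$, the element $g$ expands $\ell_+(g)$ and contracts $\ell_-(g)$. For suitable $j_n$, the points $g^{j_n}u_n$ therefore subconverge to a point of $P\cap\ell_+(g)$ other than $p_\infty$ and $p_+(g)$. As $g$ is flipping, the $g$-orbit of this point accumulates on $p_+(g)$ from both sides. Hence $q_x\neq p_+(g)$ for $x=x_+(g)$.

However, the powers $g^n$, $n\geq0$, are adapted to $x$ for a suitable $\mathcal P$. By (b) and Proposition~\ref{prop-growth}, they stay at bounded distance from the ray of $x$. They thus have the same attracting point $q_x$, a contradiction.
\end{proof}

\begin{proposition}\label{prop-regular}
If $\Gamma$ contains no singular sequence, then $\Gamma$ is Anosov and $\Omega$ is a connected component of $\Omega_\Gamma$.
\end{proposition}
\begin{proof}
If \eqref{eq-anosov} fails, there is a regular sequence $(\gamma_n)$ with
\[
\log\frac{\sigma_2(\gamma_n)}{\sigma_3(\gamma_n)}=o(|\gamma_n|).
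\]
Its flags $x_\pm=(p_\pm,\ell_\pm)$ are ordinary. By Lemma~\ref{lem-generic}, after multiplying the sequence on the left by a fixed element, we have $x_+\in\Int(V)$. The same lemma gives a flag $(p_1,\ell_1)\in P\times L$ transverse to $x_-$.

The flags $x_n=\gamma_n(p_1,\ell_1)$ tend to $x_+$, so they lie in $V\cap(P\times L)$ for large $n$. Moreover $\gamma_n^{-1}(f,\gamma_n\ell_1)\to(p_-,\ell_1)$, so $\gamma_n$ is adapted to $x_n$ for a suitable $\mathcal P$. Now (b) and Proposition~\ref{prop-growth} give $|\gamma_n|=O(\log(\sigma_2/\sigma_3)(\gamma_n))$, a contradiction.

Finally $\Omega\subset\Omega_\Gamma$ by Lemma~\ref{lem-limit}(1), and the proof of Lemma~\ref{lem-limit}(3) shows that $\partial\Omega$ is disjoint from $\Omega_\Gamma$.
\end{proof}

\section{Excluding singular sequences}\label{sec-singular}

We now assume that $\Gamma$ contains a singular sequence, and we look for a contradiction. By duality, we assume that $\Gamma$ is either irreducible or fixes a line $\ell_\infty$. We set $\A=\RP$ in the first case and $\A=\ell_\infty$ in the second one. This is a closed invariant set of ordinary points. By \eqref{eq-singular}, it contains the centre of every singular sequence with ordinary axis.

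\subsection{Existence of lunes and walls}

\begin{lemma}\label{lem-ordinaryaxis}
The group $\Gamma$ contains a singular sequence with ordinary axis.
\end{lemma}
\begin{proof}
Otherwise all singular sequences have axis $\ell_\infty$, and their centres are on $\ell_\infty$ by Lemma~\ref{lem-affine}. By \eqref{eq-N} and Lemma~\ref{lem-limit}, we have $\ell_\infty\in L$ and $\ell_\infty$ contains a wall $I$.

Let $F$ be the image of $\Gamma$ in the projective group of $\ell_\infty$. It is not virtually solvable. Its limit set is the closure of the set of points $p_+(g)$, for $g\in[\Gamma,\Gamma]$ ordinary loxodromic. These points lie on lines of $L$ other than $\ell_\infty$, hence outside $I$. So $F$ is a finitely generated non-elementary Fuchsian group of the second kind, and is virtually free.

The kernel of $\Gamma\to F$ consists of affine maps $t\mapsto rt+v$. We have $|r|=1$, since no singular sequence has an affine centre. Suppose the kernel contains a non-trivial translation, and let $g$ be as above. Up to conjugacy, this translation is not parallel to $\ell_+(g)$. Its conjugates by $g^n$ then move $\ell_+(g)$ by arbitrarily small non-zero amounts. Thus $L$ contains the pencil $p_+(g)^*$, against \eqref{eq-N}. The kernel is therefore finite, and $\Gamma$ is virtually a non-abelian free group.

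The ends of $\Omega$ are those of $\Gamma$. Since $\pi_1(\X)$ is finite, every closed two-sided surface separates $\X$. We can thus find a closed connected surface $\Sigma\subset\Omega$ cutting $\X$ into two pieces $\X_1,\X_2$, each containing ends of $\Omega$. The $\beta$-circle of $\ell_\infty$ is disjoint from $\Omega$, and we may assume that it lies in $\X_1$. Take an element of infinite order whose two fixed ends are in $\X_2$. A large power $\gamma$ of it sends $(\Omega\cap\X_1)\cup\Sigma$ into $\X_2$. The connected set $\X_1\cup\Sigma$ then misses $\gamma\Sigma$, while $\Sigma$ misses $\gamma\X_1$. Hence $\gamma\X_1\cap\X_1=\varnothing$, which contradicts the invariance of the $\beta$-circle.
\end{proof}

By \eqref{eq-N} and Lemma~\ref{lem-limit}(2), there are consequently a lune with vertex in $\A$ and a wall on an ordinary line. Considering their translates, we see that \emph{$P$ is not contained in a line and $L$ is not contained in a pencil}.

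\subsection{Open subsets of $\Omega$}
For a lune $S$ and a wall $I$, let
\[
U(S,I)=\{(t,m)\in\X\mid t\in S\setminus\ell_I,\ m\cap I\neq\varnothing\}.
\]
This is an open subset of $\Omega'$, fibering over $S\setminus\ell_I$ with connected fibers. It has two connected components when $\ell_I$ avoids the vertex of $S$.

\begin{proposition}\label{prop-access}
Let $S$ be a lune with ordinary vertex $q$, and let $y$ be an ordinary point. There is a wall $I$, on an ordinary line avoiding $q$ and $y$, such that $U(S,I)\subset\Omega$.
\end{proposition}
\begin{proof}
Let $g$, $x'$ and $t_0$ be as in Lemma~\ref{lem-fan}, with $g$ flipping (Lemma~\ref{lem-flip}). We drop $g$ from the notation for its fixed points, lines and flags.

Call \emph{lune flag} a pair $x=(q,\lambda)$ made of the vertex and a line of a lune. Call \emph{wall flag} a pair $z=(p,\ell)$ made of a point of a wall and its line. By Lemma~\ref{lem-generic}, there are ordinary flags of both kinds arbitrarily close to $x_+$, $x_-$ and $x'$. If $x$ and $z$ are transverse, the set
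\[
J(x,z)=\bigl\{(t,[t,p])\mid t\in\lambda\setminus\{q,\lambda\cap\ell\}\bigr\}
\]
is the union of two arcs contained in $\Omega'$. When $x$ is near $x_+$ and $z$ is near $x_-$, we label them $J^1(x,z)$ and $J^2(x,z)$, after the two arcs $a^1,a^2$ of $\ell_+\setminus\{p_+,p_0\}$ to which they are close.

\emph{For $x$ and $z$ in small neighbourhoods $N_+$ of $x_+$ and $N_-$ of $x_-$, the component $C^i$ of $\Omega'$ containing $J^i(x,z)$ does not depend on $x$ and $z$.} Indeed, $O$ meets $\ell_+$ and $g$ exchanges $a^1$ and $a^2$. So there is a small disc $D\subset O$ centred on $a^i$. For fixed $z\in N_-$, the flags $(t,[t,p])$ with $t\in D$ form a connected subset of $\Omega'$, which meets $J^i(x,z)$ for all $x\in N_+$. Dually, take a small disc of lines of $O^*$, centred at a line joining $p_-$ to $a^i$. For fixed $x\in N_+$, the flags $(m\cap\lambda,m)$ with $m$ in this disc form a connected subset of $\Omega'$, which meets $J^i(x,z)$ for all $z\in N_-$.

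Since $gJ^1(x,z)=J^2(gx,gz)$, we have $gC^1=C^2$.

\emph{We claim that $C^1=C^2=\Omega$.} Take a wall flag $z=(p,\ell)$ close to $x'$. It is transverse to $x_+$, and $p$ is an $\varepsilon$-fan at $x'$ with small $\varepsilon$. So $(t,[t,p])\in\Omega$ for all $t$ near $t_0\in\ell_+\setminus\ell$. Hence one arc of $J(x,z)$ lies in $\Omega$ for every lune flag $x$ close enough to $x_+$. Fix $n$ with $g^{-n}z\in N_-$, and then such an $x$ with $g^{-n}x\in N_+$. One arc of $J(g^{-n}x,g^{-n}z)$ lies in $\Omega$, so one of the $C^i$ is $\Omega$. As $\Omega$ is $g$-invariant, both are.

To conclude, let $x$ be an ordinary lune flag of $S$. By Lemma~\ref{lem-generic} there is $\gamma=g^nv\in\Gamma$ with $\gamma x\in N_+$ and $\gamma q,\gamma y\notin\ell_-$. Choose an ordinary wall flag $z\in N_-$ whose line avoids $\gamma q$ and $\gamma y$, and let $I$ be the image of its wall by $\gamma^{-1}$. Both arcs of $J(x,\gamma^{-1}z)$ lie in $\Omega$, and each component of $U(S,I)$ contains one of them.
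\end{proof}

\subsection{A compactness criterion}
We say that a subset of $G$ is \emph{$\Gamma$-bounded} if it is contained in $\K\Gamma$ for some compact set $\K\subset G$. This can be tested on sequences. Limits of closed sets are taken in the Hausdorff topology.

\begin{lemma}\label{lem-bounded}
Let $g_n\in G$, and let $S_n$ and $I_n$ be lunes and walls with $U(S_n,I_n)\subset\Omega$. Assume that $g_nS_n$ converges to a sector $S_\infty$, that $g_nI_n$ converges to a segment $I_\infty$, and that $g_nP\to P_\infty$ and $g_nL\to L_\infty$. If $P_\infty$ is not contained in a line and $L_\infty$ is not contained in a pencil, then $(g_n)$ is $\Gamma$-bounded.
\end{lemma}
\begin{proof}
The sector $S_\infty$ and the segment $I_\infty$ are a lune and a wall with respect to $(P_\infty,L_\infty)$. Let $\ell$ be the line of $I_\infty$. Choose a flag $w=(t,m)$ with $t\in S_\infty\setminus\ell$ and with $m$ meeting $I_\infty$ at a point $u$. Then $t\notin P_\infty$ and $m\notin L_\infty$, and $w\in g_n\Omega$ for large $n$. Write $w=b_nk_n$ with $b_n\in g_n\Gamma$ and $k_n\in K$. We have $b_nP\to P_\infty$ and $b_nL\to L_\infty$.

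It suffices to show that $(b_n)$ is bounded. If not, we may assume that $k_n\to(t',m')\in\Omega$ and that $(b_n)$ is of one of the three types.

Suppose $(b_n)$ is regular. Since $P$ and $P_\infty$ are not contained in lines, and $L$ and $L_\infty$ are not contained in pencils, we get $x_+\in P_\infty\times L_\infty$ and $x_-\in P\times L$. As in Lemma~\ref{lem-limit}(3), it follows that $w\in\B(x_+)$, a contradiction.

Suppose $(b_n)$ is singular. In the same way $p_+\in P_\infty$ and $\ell_-\in L$. Thus $t\neq p_+$, which forces $t'\in\ell_-$. As $m'\neq\ell_-$, we get $m=\varphi(t')$. The point $u\in P_\infty$ is a limit of points $b_nu_n$ with $u_n\in P$. If $u\neq p_+$, then $u_n\to\varphi^{-1}(m)=t'\in O$, which is absurd. So $p_+=u\in I_\infty$. Now for each $\lambda\in L\setminus\{\ell_-\}$, the line $\varphi(\lambda\cap\ell_-)=\lim b_n\lambda$ belongs to $L_\infty$ and meets $I_\infty$, so it equals $\ell$. All lines of $L$ therefore pass through $\varphi^{-1}(\ell)$, a contradiction.

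The case where $(b_n^{-1})$ is singular is dual, with $S_\infty$ in the role of $I_\infty$.
\end{proof}

\subsection{A bounded orbit of the diagonal group}
The \emph{homothety} with centre $y$, axis $\ell\not\ni y$ and ratio $u>0$ is the map $t\mapsto ut$ in the affine chart $\RP\setminus\ell$ with origin $y$. From now on $e_1,e_2,e_3$ denote the vertices of a projective triangle, $\ell_i$ its line opposite to $e_i$, and $T$ the associated group of positive diagonal matrices.

\begin{lemma}\label{lem-zoom}
Let $S$ be a lune with ordinary vertex $q$, and let $y\neq q$ be an ordinary point of $P$ on a boundary line of $S$. Assume that some line $\mu\in L$ passes through $y$ but not through $q$. Then for any axis, the homotheties $E_u$ with centre $y$ and ratio $u\geq1$ form a $\Gamma$-bounded set.
\end{lemma}
\begin{proof}
Changing the axis conjugates $E_u$ by a map $n\colon t\mapsto t/(1+\psi(t))$ with $\psi$ linear. Since $E_un^{-1}E_u^{-1}\to1$ as $u\to\infty$, this multiplies $E_u$ on the left by a bounded element. We may thus take as axis the line $\ell_I$ of a wall $I$ given by Proposition~\ref{prop-access}.

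Then $E_uI=I$, and $E_uS$ converges as $u\to\infty$ to a half-plane, that is, a sector bounded by $[q,y]$ and $\ell_I$. Any limit of $E_uP$ contains $I$ and $y$. Any limit of $E_uL$ contains the lines of the limit sector, as well as $\mu$, which misses its vertex. So Lemma~\ref{lem-bounded} applies.
\end{proof}

\begin{proposition}\label{prop-flat}
There is a triangle such that $T$ is $\Gamma$-bounded, and such that a sector $S_0$ bounded by $\ell_1$ and $\ell_2$ is a lune.
\end{proposition}
\begin{proof}
\emph{Step 1: there is a lune as in Lemma~\ref{lem-zoom}, with vertex in $\A$.} Take a lune $S$ with vertex $q\in\A$, and a wall $I$ given by Proposition~\ref{prop-access}. The homotheties $H_s$ with centre $q$ and axis $\ell_I$ preserve $S$, $I$, $q\in P$ and $\ell_I\in L$. They are $\Gamma$-bounded by Lemma~\ref{lem-bounded}.

Write $H_{s_n}=b_n\gamma_n$ with $s_n\to0$, $b_n\to b$ and $\gamma_n\in\Gamma$. The sequence $(\gamma_n)$ is singular with axis $\ell_I$, centre $b^{-1}q\in\A$, and $\varphi(t)=b^{-1}[q,t]$. Let $J$ be a component of $\ell_I\cap O$. It is a segment since $I\subset P$, and $\varphi(J)$ is a lune. The two endpoints $a$ of $J$ give points $b^{-1}a=\lim\gamma_na$ of $P$ on its boundary lines, at least one of which is ordinary. They lie on $b^{-1}\ell_I=\lim\gamma_n\ell_I\in L$, which misses the vertex.

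\emph{Step 2: a quadrant of $T$ is $\Gamma$-bounded.} Let $S$ and $y$ be given by Step 1. Choose the triangle so that $e_1=y$, $e_3$ is the vertex of $S$, and $e_2$ is on the other boundary line. Then $S$ is $T$-invariant. Let $E_u$ and $H_s$ be the homotheties with centres $e_1$ and $e_3$ and axes $\ell_1$ and $\ell_3$. They generate $T$. We claim that $\{H_sE_u\mid s,u\geq1\}$ is $\Gamma$-bounded.

Consider sequences $s_n,u_n\geq1$. By Lemma~\ref{lem-zoom} we may assume that $E_{u_n}=b_n\gamma_n$ with $b_n\to b$, and it is enough to treat the case $s_n\to\infty$. The sectors $S_n=b_n^{-1}S=\gamma_nS$ are lunes, converging to the lune $b^{-1}S$, whose vertex is in $\A$. Let $I$ be a wall given by Proposition~\ref{prop-access} for $b^{-1}S$. For large $n$, each of the two components of $U(S_n,I)$ meets $U(b^{-1}S,I)$, so $U(S_n,I)\subset\Omega$.

Set $g_n=H_{s_n}b_n$. Then $g_nS_n=S$. Since $e_3\notin b\ell_I$, the segments $g_nI$ converge to a segment of $\ell_3$, namely the projection of $bI$ from $e_3$. Any limit of $g_nP$ contains this segment and $e_3$. Any limit of $g_nL$ contains $\ell_3$ and the lines of $S$. By Lemma~\ref{lem-bounded}, $(g_n)$ is $\Gamma$-bounded, and so is $H_{s_n}E_{u_n}=g_n\gamma_n$.

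\emph{Step 3.} Let $\K\Gamma$ contain the quadrant, with $\K$ compact. Along a subsequence, $H_nE_n=b_n\gamma_n$ with $b_n\to b$. For any $\tau\in T$, the element $\tau H_nE_n$ is in the quadrant for large $n$. Thus $\tau b_n\in\K\Gamma$, and $\tau b\in\K\Gamma$. Moreover $b^{-1}S=\lim\gamma_nS$ is a lune. The image of our triangle by $b^{-1}$ has the required properties.
\end{proof}

\subsection{Isolation}

\begin{proposition}\label{prop-lattice}
The group $\Gamma$ contains a lattice of a conjugate of $T$.
\end{proposition}
\begin{proof}
Let $T$ and $S_0$ be given by Proposition~\ref{prop-flat}. Write the closure of $T\Gamma$ as $\Y\Gamma$, with $\Y$ compact. For every $b\in\Y$ the sector $b^{-1}S_0$ is a lune, being a limit of $\Gamma$-translates of $S_0$.

\emph{Step 1: for $i\in\{1,2\}$, there are finitely many closed non-trivial arcs of $\ell_i\setminus\{e_3\}$ such that $bP$ contains one of them whenever $b\in\Y$ and $b^{-1}\ell_i$ is ordinary.} Let $\Y_i$ be the compact set of $b'\in\Y$ with $b'^{-1}e_i\in\A$. By \eqref{eq-N}, for each $b'\in\Y_i$ there is a closed arc $\sigma\subset\ell_i\setminus\{e_3\}$ such that the lines $[e_i,t]$, $t\in\sigma$, are outside $b'L$. This condition is open in $b'$, so finitely many arcs suffice.

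Now let $b\in\Y$ with $b^{-1}\ell_i$ ordinary. Let $h_n\in T$ be homotheties with centre $e_i$, axis $\ell_i$ and ratio tending to $0$. After extraction, $h_nb=b_n\gamma_n$ with $b_n\to b'\in\Y$. The sequence $(\gamma_n)$ is singular with axis $b^{-1}\ell_i$, centre $b'^{-1}e_i$, and $\varphi(b^{-1}t)=b'^{-1}[e_i,t]$. So $b'\in\Y_i$, and Lemma~\ref{lem-limit}(2) shows that $bP$ contains the arc $\sigma$ associated with $b'$.

\emph{Step 2: the set $\{b^{-1}S_0\mid b\in\Y\}$ is finite.} Let $b_n\to b$ in $\Y$, and set $c_n=bb_n^{-1}\to1$. It is enough to show that $c_n\ell_i=\ell_i$ for $i=1,2$ along a subsequence, since then $c_nS_0=S_0$ for large $n$. This is clear if $b_n^{-1}\ell_i=\ell_\infty$ for infinitely many $n$. Otherwise we may assume that all $b_nP$ contain the same arc $\sigma$ of Step 1.

Then $bP$ contains $\sigma$ and $c_n\sigma$, and is disjoint from $S_0$ and $c_nS_0$. Near an interior point of $\sigma$, the sector $S_0$ is one side of $\ell_i$, say the upper one, and $c_nS_0$ is the upper side of $c_n\ell_i$. As $c_n\sigma$ misses $S_0$, the line $c_n\ell_i$ is nowhere above $\ell_i$ near this point. As $\sigma$ misses $c_nS_0$, it is nowhere below. So the two lines are equal.

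\emph{Step 3.} If $\tau=b\gamma\in T$ with $b\in\Y$ and $\gamma\in\Gamma$, then $\gamma S_0=b^{-1}S_0$. By Step 2, such $\gamma$ lie in finitely many left cosets of the stabilizer of $S_0$ in $\Gamma$. The stabilizer of $S_0$ in $G$ has finitely many components. Its identity component is $Q=N\rtimes T$, where $N\simeq\R^2$ is the unipotent group preserving each line through $e_3$. Hence $T\subset\K\Gamma_0$, with $\Gamma_0=\Gamma\cap Q$ and $\K\subset Q$ compact.

The projection of $\Gamma_0$ to $T$ is therefore cocompact. So $\Gamma_0$ contains an element $\gamma$ with distinct eigenvalues which contracts $N$ by conjugation. By discreteness $\Gamma_0\cap N$ is trivial, and $\Gamma_0$ is abelian. It lies in the centralizer of $\gamma$ in $Q$, which is a conjugate of $T$, and it is a lattice there.
\end{proof}

\subsection{The contradiction}
Changing the triangle, we have a lattice $\Delta\subset\Gamma$ of $T$. By recurrence in the torus $T/\Delta$, there are sequences of $\Delta$ asymptotic to homotheties with centre $e_i$, axis $\ell_i$ and ratio tending to $0$. They are singular, with $\varphi(t)=[e_i,t]$. Lemma~\ref{lem-limit} gives $e_i\in P$, $\ell_i\in L$, and
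\begin{equation}\label{eq-exact}
t\in\ell_i\cap O\quad\Longrightarrow\quad [e_i,t]\in L\ \text{ and }\ [e_i,t]\setminus\{e_i\}\subset O.
\end{equation}
This holds for any lattice of a conjugate of $T$ contained in $\Gamma$. We call \emph{edges} the six open arcs into which the vertices cut the lines $\ell_i$.

\begin{lemma}\label{lem-centralizer}
Let $h\in\Gamma$ be a non-trivial homothety with axis $\ell$, and $Z$ its centralizer in $\Gamma$. The image of $Z$ in the projective group of $\ell$ is an elementary Fuchsian group.
\end{lemma}
\begin{proof}
This image $F$ is discrete, because $\langle h\rangle$ is cocompact in the centre of the centralizer of $h$ in $G$. Assume that $F$ is non-elementary, with limit set $\Lambda_F\subset\ell$. We work in the affine chart $\RP\setminus\ell$ whose origin is the centre of $h$, and denote by $D_t$ the line through the origin with direction $t\in\ell$. We claim that for distinct $t,t'\in\Lambda_F$,
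\begin{equation}\label{eq-strip}
v\in D_t\cap O\quad\Longrightarrow\quad[v,t']\in L\ \text{ and }\ [v,t']\setminus\{t'\}\subset O.
\end{equation}
If $t,t'$ are the fixed points of an element $z\in Z$ with hyperbolic image, this is \eqref{eq-exact} for the lattice $\langle z^2,h\rangle$. Such pairs $(t_n,t'_n)$ approximate any pair $(t,t')$. For $v'\in[v,t']\setminus\{t'\}$ and large $n$, the line $[v',t'_n]$ meets $D_{t_n}$ near $v$, hence in $O$. Thus $v'\in O$, and $[v,t']\in L$ since $L$ is closed. This proves \eqref{eq-strip}.

Fix distinct $t_1,t_2,t_3\in\Lambda_F$, and let $W$ be the set of non-zero vectors of $D_{t_1}$ lying in $O$. It is open, and non-empty by \eqref{eq-N}. By \eqref{eq-strip}, $W$ is preserved by any composition of parallel projections between lines $D_t$, $t\in\Lambda_F$, with directions in $\Lambda_F$, that starts and ends on $D_{t_1}$.

Project to $D_{t_2}$ along $t_3$ and come back along $t_4\in\Lambda_F$. This multiplies vectors by a factor different from $1$, which tends to $1$ as $t_4\to t_3$. Exchanging $t_3$ and $t_4$ gives the inverse factor. Since $\Lambda_F$ is perfect, $W$ is invariant under a dense subgroup of $\R_{>0}$.

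Next choose vectors $v_i\in D_{t_i}\setminus\{0\}$ with $v_1+v_2+v_3=0$. Projecting successively along $t_3$, $t_1$ and $t_2$ gives $v_1\mapsto-v_2\mapsto v_3\mapsto-v_1$. Hence $W=-W$, and $W$ contains all non-zero vectors of $D_{t_1}$. By \eqref{eq-strip}, the closed set $L$ contains the pencil $t_2^*$, which contradicts \eqref{eq-N}.
\end{proof}

\begin{lemma}\label{lem-pure}
Each edge is contained in $P$ or in $O$.
\end{lemma}
\begin{proof}
Suppose that an edge, say of $\ell_3$, meets both $P$ and $O$. The group $\Delta$ acts on this edge through a subgroup of $\R_{>0}$, which cannot be dense. It is therefore cyclic, and $\Delta$ contains a non-trivial homothety $h$ with centre $e_3$ and axis $\ell_3$. Let $Z$ and $F$ be as in Lemma~\ref{lem-centralizer} and its proof. We show that $F$ is non-elementary.

If $e_3$ is fixed by $\Gamma$, then $\Gamma$ is reducible and $\ell_\infty=\ell_3$. So $Z=\Gamma$, and $F$ is not virtually solvable.

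Assume now that $e_3$ is ordinary. Some component $J$ of $\ell_3\cap O$ has an endpoint $y\in P$ inside the edge. This point is ordinary, since $\Delta$ does not fix it. By \eqref{eq-exact}, the sector with vertex $e_3$ over $J$ is a lune, and Lemma~\ref{lem-zoom} applies with $\mu=\ell_3$. Let $E_n$ be the homothety with centre $y$, axis $\ell_2$ and ratio $n$. It commutes with $h$, and $E_n=b_n\gamma_n$ with $(b_n)$ bounded and $\gamma_n\in\Gamma$.

The elements $\gamma_nh\gamma_n^{-1}=b_n^{-1}hb_n$ of $\Gamma$ are bounded, hence constant along a subsequence, which we index from $n_0$. Then $\gamma_{n_0}^{-1}\gamma_n$ belongs to $Z$, and is the product of a bounded element commuting with $h$ by $E_n$. So $y$ is a limit point of $F$. The points $e_1$ and $e_2$ are also limit points, because $\Delta\subset Z$. Thus $F$ is non-elementary.

In both cases this contradicts Lemma~\ref{lem-centralizer}.
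\end{proof}

\begin{proposition}\label{prop-nosingular}
Under assumption \eqref{eq-N}, the group $\Gamma$ contains no singular sequence.
\end{proposition}
\begin{proof}
We keep the notation above. If $\Gamma$ fixes $\ell_\infty$, it is one of the lines $\ell_i$, and we number them so that $\ell_\infty=\ell_3$. In all cases $e_1,e_2,\ell_1,\ell_2$ are ordinary. By \eqref{eq-N} and Lemma~\ref{lem-limit}(2), each of $\ell_1$ and $\ell_2$ contains a wall and meets $O$. By Lemma~\ref{lem-pure}, each of them has one edge in $P$ and one edge in $O$.

In the affine chart $\RP\setminus\ell_3$, the two edges contained in $P$ are half-lines bounding a closed quadrant $C$. Applying \eqref{eq-exact} to the two other edges, we see that $P\setminus\ell_3\subset C$.

If $\Gamma$ fixes $\ell_3$, all translates of one of these half-lines lie in $C$. The linear part of $\Gamma$ then preserves a non-zero closed convex cone contained in a quadrant. So $\Gamma$ fixes a point of $\ell_3$, hence a flag, which is impossible.

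If $\Gamma$ is irreducible, Lemma~\ref{lem-generic} gives a loxodromic element $g\in\Gamma$ such that $p_-(g)$ is on no line $\ell_i$ and $\ell_-(g)$ contains no vertex $e_i$. The point $p_-(g)\in P$ is interior to $C$. So $\ell_-(g)$ crosses one of the two half-lines transversally, at a point other than $p_-(g)$. By the dual of Lemma~\ref{lem-dynamics}(1), the images of this half-line by $g^n$ accumulate on the whole of $\ell_+(g)$. Thus $\ell_+(g)\subset P$, which contradicts \eqref{eq-N}.
\end{proof}

\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{thm-main}}
The conclusion is unchanged by passing to a subgroup of finite index. If \eqref{eq-N} fails, the theorem follows from Lemma~\ref{lem-convex} or its dual. If \eqref{eq-N} holds, it follows from Propositions~\ref{prop-nosingular} and~\ref{prop-regular}.\qed

\subsection{Proof of Corollary \ref{cor-groups}}
A torsion-free Anosov subgroup of $\SL_3(\R)$ is a free group or a closed surface group \cite[Theorem 1.1]{CT}. With Selberg's lemma and Theorem~\ref{thm-main}, this gives the first claim. The fundamental group of a closed hyperbolic three-manifold has cohomological dimension three and is not virtually solvable, which gives the second one.\qed

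\subsection{Proof of Corollary \ref{cor-bouquet}}
We may assume that $\Gamma$ is non-trivial. The holonomy is trivial on a neighbourhood of the embedded bouquet. So this neighbourhood lifts to an open set $U\subset\Omega$, which contains a bouquet $\B(x)$ and is disjoint from its translates.

We use Klein's combination, as in \cite{MM} and \cite[\S3.4]{FM}. Choose a loxodromic element $g$ with $x_\pm(g)$ close to $x$. Let $H^-\subset U$ be a small closed handlebody neighbourhood of $\B(x_-(g))$. After replacing $g$ by a large power, $H^+=\X\setminus g(\Int H^-)$ is contained in $U$ and disjoint from $H^-$. The set
\[
D=\Omega\setminus\Gamma\cdot\Int(H^-\cup H^+)
\]
is connected, and $\Gamma\backslash D$ is compact. By the ping-pong argument, $\Gamma'=\langle\Gamma,g\rangle$ is a discrete group isomorphic to $\Gamma*\Z$. It acts properly and cocompactly on $\Gamma'\cdot D$, which is open and connected.

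The group $\Gamma'$ contains a non-abelian free group, so it is Anosov by Theorem~\ref{thm-main}. It has infinitely many ends, so it is virtually free by \cite[Theorem 1.1]{CT}. Its free factor $\Gamma$ is quasi-isometrically embedded, and is therefore virtually free and Anosov.

Finally, since $\Omega$ contains a bouquet, $O$ meets every line and $O^*$ meets every pencil. The proofs of Lemma~\ref{lem-limit}(1) and (3) for regular sequences then apply to $\Gamma$, even if it is virtually solvable. They show that $\Omega$ is open and closed in $\Omega_\Gamma$.\qed

\end{document}
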